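\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\dS}{\dot S}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\wind}{wind}

\begin{document}

\title[Open books of contact instantons]{Open books of contact instantons: existence and uniqueness for a prescribed contact triad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the existence problem for finite energy foliations, in Hofer's generalized sense, for generic contact forms on all closed three-manifolds. For an open and dense set of contact forms $\lambda$ and for every compatible $J$, the complement of finitely many closed Reeb orbits fibers over the circle so that each fiber is a finite energy solution of
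$$
\overline\del^\pi w=0,\qquad d(w^*\lambda\circ j)=0 .
$$
More precisely, every $\del$-strong Birkhoff section can be moved along the Reeb flow to a page of a unique such fibration. Its genus is arbitrary, and its boundary orbits may be degenerate, multiply covered and of either sign. Earlier constructions in positive genus required $\lambda$ and $J$ to be specially chosen. The main ingredient is an a priori $C^0$ estimate, derived on the contact manifold itself.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected three-manifold with a contact form $\lambda$. Write $\xi=\ker\lambda$, let $X$ be the Reeb vector field and $\phi^\tau$ its flow, and let $\pi:TM\to\xi$ be the projection along $X$. A complex structure $J$ on $\xi$ compatible with $d\lambda$ completes these data to a \emph{contact triad} $(M,\lambda,J)$. We use the terminology of Oh and Wang \cite{OW}.

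\begin{defn}
A map $w$ from a punctured Riemann surface $(\dot\Sigma,j)$ to $M$ is a \emph{contact instanton} if
\begin{equation}\label{eq:inst}
J\circ\pi dw=\pi dw\circ j,\qquad d(w^*\lambda\circ j)=0 .
\end{equation}
Its \emph{charge} at a puncture is the period of $w^*\lambda\circ j$ around that puncture.
\end{defn}

If all charges vanish, then
\begin{equation}\label{eq:hofer}
w^*\lambda\circ j=da+\theta
\end{equation}
for a function $a$ and a harmonic one-form $\theta$ on the closed surface. When $\theta=0$, as is automatic in genus zero, $(a,w)$ is a pseudoholomorphic curve in $\R\times M$. The \emph{Hofer energy} is the supremum of $\int d(\varphi(a)w^*\lambda)$ over smooth nondecreasing $\varphi:\R\to[0,1]$.

Hofer, Wysocki and Zehnder \cite{HWZ2} proved that for a generic triad on the tight three-sphere, the complement of finitely many closed orbits is foliated by projections of finite energy spheres. On other manifolds one expects leaves of positive genus, and for index reasons these cannot be pseudoholomorphic for generic $J$. Hofer \cite{Ho} introduced the term $\theta$ to remove this obstruction. The basic existence problem of the resulting program \cite{Ho,ACH,Ab} is the following.

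\begin{ques}\label{ques}
For a generic contact triad on an arbitrary closed three-manifold, is the complement of finitely many closed Reeb orbits foliated by finite energy solutions of \eqref{eq:inst}, \eqref{eq:hofer}?
\end{ques}

We show that the answer is yes, and that the foliation can be taken to be a fibration over the circle. For a link $L$ of closed orbits, let $\widehat M$ be the compact manifold obtained by replacing $L$ with its circle bundle of normal rays. The flow extends smoothly to $\widehat M$ and acts on the boundary tori by its linearization.

\begin{defn}[cf.\ \cite{CDHR}]
A \emph{$\del$-strong Birkhoff section} with binding $L$ is an immersion of a compact connected surface $S$ into $M$ with the following properties. It maps $\del S$ onto $L$ and $\dS:=S\setminus\del S$ into $M\setminus L$. Its lift to $\widehat M$ is an embedding which is transverse to the flow and meets every trajectory in forward and backward time.
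\end{defn}

Connectedness is no restriction, since a component of a cross section of a flow on a compact connected manifold is again a cross section. For $h\in C^\infty(\dS)$ put
$$
w_h(z)=\phi^{h(z)}(z).
$$
This is an immersion transverse to $X$. Hence there is a unique complex structure $j_h$ on $\dS$ for which the first equation of \eqref{eq:inst} holds.

\begin{defn}
An \emph{instanton section} is a bounded function $h\in C^\infty(\dS)$ such that $w_h^*\lambda\circ j_h$ is closed and has zero period around each end of $\dS$.
\end{defn}

\begin{thm}\label{thm:main}
Let $(M,\lambda,J)$ be any contact triad on a closed connected three-manifold, and let $S$ be a $\del$-strong Birkhoff section with binding $L$. Fix $z_0\in\dS$.
\begin{enumerate}
\item For each $y\in\R$ there is exactly one instanton section $h_y$ with $h_y(z_0)=y$. The map $(z,y)\mapsto(z,h_y(z))$ is a diffeomorphism of $\dS\times\R$.
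\item The maps $w_{h_y}$ are embeddings transverse to $X$. Their images are the fibers of a smooth fibration $M\setminus L\to S^1$.
\item Each $(\dS,j_{h_y})$ is a punctured Riemann surface, and the map $(a,w_{h_y})$ given by \eqref{eq:hofer} is proper and has finite Hofer energy. If a component of $\del S$ covers the orbit $\gamma$ with degree $q$, then the corresponding puncture has the sign of $q$ and is asymptotic to the $|q|$-fold cover of $\gamma$.
\end{enumerate}
\end{thm}

Here $S$ is oriented by $d\lambda$. Neither $\lambda$ nor $J$ is assumed to be generic or to have a normal form near $L$.

Colin, Dehornoy, Hryniewicz and Rechtman \cite{CDHR} proved that on every closed three-manifold, a $C^\infty$-open and dense set of contact forms admit $\del$-strong Birkhoff sections. Their results also cover all contact forms with Anosov Reeb flow. Combining this with Theorem \ref{thm:main} answers Question \ref{ques}.

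\begin{cor}\label{cor:generic}
On every closed connected three-manifold there is a $C^\infty$-open and dense set of contact forms with the following property. For every compatible $J$, the complement of a link of closed Reeb orbits fibers smoothly over $S^1$, and the fibers are embedded contact instantons with zero charges and finite Hofer energy. Every contact form with Anosov Reeb flow has this property.
\end{cor}

In genus zero the theorem is a statement about ordinary pseudoholomorphic curves.

\begin{cor}
For every compatible $J$, the interior of a $\del$-strong Birkhoff section of genus zero can be moved along the Reeb flow to a fiber of a fibration of $M\setminus L$ by projected finite energy spheres.
\end{cor}

These open books are rational and may have negative punctures. We make no claim of smoothness across the binding, where different pages can be tangent to each other.

The known obstacle to Question \ref{ques} is that the Hofer energy does not control $\theta$, so that spaces of solutions need not have a natural compactification; see \cite{ACH,Ab}. The compactness theorem of Doicu and Fuchs \cite{DF} assumes bounds on the harmonic forms. We avoid this obstacle by adopting the central idea of \cite{OW}. This is to leave $w^*\lambda\circ j$ undecomposed, to treat \eqref{eq:inst} as an elliptic system for $w$ alone, and to use the $d\lambda$-area and the charges as the basic quantities. For the maps $w_h$ the system becomes a scalar conservation law, and the charges are its fluxes at infinity. Its ellipticity can degenerate exponentially as $|h|\to\infty$, so everything depends on a bound for $h$.

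This bound is Theorem \ref{thm:C0}. All the surfaces $w_h$ have the same finite $d\lambda$-area. If one of them climbs through many fundamental domains of the cyclic cover of $M\setminus L$, it therefore crosses some slab with very little area. We prove that an instanton cannot cross a slab in this way.

The closest earlier result is that of Abbas \cite{Ab}; see also von Bergmann \cite{vB}. For a given contact \emph{structure} they produce an open book of solutions of \eqref{eq:hofer}, with a specially constructed contact form and a suitable $J$. They start from Wendl's holomorphic open books for stable Hamiltonian structures \cite{We2}. The foliations of overtwisted manifolds in \cite{We1} also use special contact forms. For prescribed contact forms, the general existence results known to us, such as \cite{HWZ2,HSW}, concern genus zero. The broken books of \cite{CDR} and the Birkhoff sections of \cite{CDHR,CM} have arbitrary genus, but they are obtained by cutting and pasting and do not solve an elliptic equation.

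Several of our tools are borrowed. Graphs along the Reeb flow are used in \cite{Ab}. The test functions in Lemma \ref{lem:compare} go back to Artola \cite{Ar}. The construction of a foliation from an ordered family of solutions is modeled on Moser \cite{Mo}, and the winding argument in Section \ref{sec:smooth} adapts that of \cite{HWZ1}.

\section{Review of Birkhoff sections and asymptotic operators}

Since $S$ is a cross section in $\widehat M$, the map
$$
S\times\R\to\widehat M,\qquad (z,\tau)\mapsto\phi^\tau(z)
$$
is an infinite cyclic covering, and $X$ lifts to $\del_\tau$. The deck group is generated by
\begin{equation}\label{eq:deck}
\Theta(z,\tau)=(f_0(z),\tau+\ell_0(z)).
\end{equation}
Here $f_0:S\to S$ is the inverse of the return map and $\ell_0>0$ is the backward return time. Both are smooth up to $\del S$, and $f_0$ preserves $d\lambda|_S$.

Let $b$ be a component of $\del S$, with the boundary orientation. It covers a simple orbit $\gamma$ with some degree $q\ne0$. Let $\sigma=\pm1$ be the sign of $q$, let $T$ be $|q|$ times the period of $\gamma$, and parametrize $b$ as a loop $\gamma_b:\R/T\Z\to M$ with $\dot\gamma_b=\sigma X$. The lift of $b$ to $\widehat M$ is a field of rays in $\gamma_b^*\xi$. We measure winding numbers of nowhere zero sections relative to this field.

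The linearized flow defines a connection $D_t$ on $\gamma_b^*\xi$. The \emph{asymptotic operator} $A=-JD_t$ is self-adjoint with discrete spectrum. We use two standard facts, neither of which requires $\ker A=0$.

\begin{enumerate}
\item[(A1)] \cite[\S3]{HWZ1} Eigenfunctions of $A$ have no zeros. Their winding number depends only on the eigenvalue and is a nondecreasing function of it. Each integer is attained by exactly two eigenvalues, counted with multiplicity.
\item[(A2)] \cite[Appendix A]{Si} Let a real linear Cauchy--Riemann operator on $[0,\infty)\times\R/T\Z$ converge exponentially, with all derivatives, to $\del_s-A$. Then every nonzero exponentially decaying solution has the form $e^{\nu s}(e_\nu(t)+o(1))$, where $e_\nu$ is an eigenfunction with eigenvalue $\nu<0$.
\end{enumerate}
In (A2) the complex structures of the cylinder and of the bundle may converge exponentially to the standard ones. An exponentially small change of coordinates and trivialization reduces this to the case treated in \cite{Si}.

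\begin{lem}\label{lem:ruled}
Let $\mathsf e$ be an eigenfunction of $A$ with winding number $0$ and eigenvalue $\nu$. Then $\nu<0$. For small $\rho_0$ the annulus
$$
R(\rho,t)=\exp_{\gamma_b(t)}(\rho\,\mathsf e(t)),\qquad 0\le\rho\le\rho_0,
$$
is embedded in $\widehat M$ and transverse to $X$. For every component $b'$ of $\del S$ lying over $\gamma$, it has a lift to $S\times\R$ which is the graph of a smooth function over a collar of $b'$.
\end{lem}

\begin{proof}
Let $Y$ be the vector field on the boundary torus which generates rotation by $J$. Since $D_t\mathsf e=\nu J\mathsf e$, the loop of rays $t\mapsto[\mathsf e(t)]$ is an integral curve of $\sigma X+\nu Y$. It is homotopic to the embedded essential circle $b$, so its class is primitive and it is embedded.

The circle $b'$ is parallel to $b$, so the loop lifts to a generator of $\pi_1(b'\times\R)$. As $\del_\tau$ has no closed trajectory, $\nu\neq0$. The lift is therefore transverse to $\del_\tau$. Its projection to $b'$ is a local diffeomorphism of degree $\pm1$, so it is a graph. The assertions about $R$ follow for small $\rho_0$.

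Put $\rho=e^{\nu s}$. Then
\begin{equation}\label{eq:frame}
\pi\del_sR=\rho\,(\nu\mathsf e+O(\rho)),\qquad
\pi\del_tR=\rho\,(D_t\mathsf e+O(\rho))=\rho\,(\nu J\mathsf e+O(\rho)).
\end{equation}
Thus $(s,t)$ is positively oriented for $d\lambda$. The flow preserves $d\lambda$, and increasing $t$ gives the boundary orientation of $b$. Hence the boundary lies at $s=+\infty$, which means $\nu<0$.
\end{proof}

For each $\gamma\subset L$ we fix one component $b$ over it. We let $-\kappa<0$ be the largest eigenvalue with winding number $0$, and we fix a corresponding annulus $R$. It provides coordinates $(s,t)$, with $\rho=e^{-\kappa s}$, on every end of $\dS$ over $\gamma$. The dependence of $\kappa,\sigma,T,A$ on the end is suppressed.

Extend $\rho$ to a positive smooth function on $\dS$. Fix a metric on $\dS$ equal to $ds^2+dt^2$ on the ends. Norms, divergences and integrals of functions refer to this metric.

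\section{The contact instanton equation for graphs}

On $\dS\times\R$ we have $\lambda=d\tau+\beta$, where $\beta$ is the restriction of $\lambda$ to $\{\tau=0\}$. Let $J(z,\tau)$ be the pull-back of $J$ by the isomorphism $d\phi^\tau\circ\pi:T_z\dS\to\xi_{\phi^\tau(z)}$. Then
$$
w_h^*\lambda=dh+\beta,\qquad j_h(z)=J(z,h(z)),\qquad w_h^*d\lambda=d\beta .
$$
For $E\subset\dS$ we write $|E|=\int_Ed\beta$, and we put $\mathcal A=|\dS|<\infty$.

Define a positive symmetric endomorphism $P(z,\tau)$ of $T_z^*\dS$ by
$$
-\alpha'\wedge(\alpha\circ J(z,\tau))=\langle P(z,\tau)\alpha,\alpha'\rangle\,d\mathrm{vol}.
$$
The system \eqref{eq:inst} for $w_h$ is then the single equation
\begin{equation}\label{eq:scalar}
\Div\big(P(z,h)(dh+\beta)\big)=0 .
\end{equation}
The charge at an end is minus the outward flux of $P(z,h)(dh+\beta)$.

Replacing $\tau$ by $\tau-k(z)$, with $k$ smooth and bounded, changes neither the form of these identities nor the content of Theorem \ref{thm:main}. We use this freedom to make $h=0$ a solution near infinity.

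\begin{prop}\label{prop:ref}
After such a change of coordinate, the following hold.
\begin{enumerate}
\item The form $\beta$ is bounded with all derivatives. So are $P$ and $P^{-1}$ on $\dS\times[-K,K]$, for each $K$. The form $d\beta$ is comparable to $\rho^2d\mathrm{vol}$, and $\oint_{\{s\}\times\R/T\Z}\beta=\sigma T+O(e^{-\kappa s})$.
\item There are a compact set $\Sigma_0\subset\dS$ and $a_0\in C^\infty(\dS)$ with $\beta\circ J(\cdot,0)=da_0$ outside $\Sigma_0$.
\item There is a smooth $\Theta$-invariant function $\varrho>0$ on $\dS\times\R$ with $\del_\tau\log\varrho$ bounded. The function $\varrho(\cdot,0)$ is comparable to $\rho$ and equals $e^{-\kappa\sigma a_0}$ outside $\Sigma_0$.
\item A positive power $D$ of $\Theta$ has the form $D(z,\tau)=(f(z),\tau+\ell(z))$ with $2\le\ell\le C_1$. The function $\ell$ is Lipschitz, $f$ is bi-Lipschitz and preserves $d\beta$, and $\rho\circ f$ is comparable to $\rho$.
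\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:ruled}, a first change with $k\in C^\infty(S)$ makes each end of $\{\tau=0\}$ a lift of one of the annuli $R$. By \eqref{eq:frame}, the vectors $\rho^{-1}\pi\del_sR$ and $\rho^{-1}\pi\del_tR$ form a frame of $\xi$ which is smooth up to $\rho=0$. Hence the components of $J(z,\tau)$ and $\beta$ in the coordinates $(s,t)$ are smooth functions of $(\rho,t,\tau)$. At $\rho=0$ we have $\beta=\sigma\,dt$, and $J(z,0)$ is the standard structure. In particular (1) holds at this stage.

On an end consider the operator
$$
N(v)=\Div(P(z,v)(dv+\beta)).
$$
As $s\to\infty$ it converges, at the rate $e^{-\kappa s}$, to a translation invariant operator $N_\infty$ with $N_\infty(0)=0$. The linearization $\mathcal L$ of $N_\infty$ at $0$ is the Laplacian plus lower order terms independent of $s$. For $\delta$ outside a discrete set,
$$
\mathcal L:e^{-\delta s}W^{5,2}(\R\times\R/T\Z)\to e^{-\delta s}W^{3,2}(\R\times\R/T\Z)
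$$
is an isomorphism \cite{LM}. Fix such a $\delta\in(0,\kappa)$.

Write $N(v)=N(0)+\mathcal Lv+E(v)$, and let $\chi_n$ be a cutoff which vanishes for $s\le n$ and equals $1$ for $s\ge n+1$. In the weighted norms, $\chi_nN(0)=O(e^{-(\kappa-\delta)n})$. The map $\chi_nE$ vanishes at $0$ and has Lipschitz constant $O(e^{-\delta n})$ on the unit ball. Thus
$$
v\mapsto-\mathcal L^{-1}\chi_n\big(N(0)+E(v)\big)
$$
is a contraction of the unit ball for large $n$.

Its fixed point solves $N(v)=0$ for $s\ge n+1$. By elliptic regularity $v=O(e^{-\delta s})$ with all derivatives. The closed form $(dv+\beta)\circ J(z,v)$ equals $\sigma\,ds+O(e^{-\delta s})$. Its period is therefore zero, and it has a primitive $a_0=\sigma s+o(1)$. We use the same $v$ on all ends over $\gamma$, cut it off, and change $\tau$ once more by this function. This preserves (1) and gives (2), after extending $a_0$ to $\dS$.

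For (3), let $r$ be a boundary defining function of $\widehat M$. The function $X\log r$ is bounded because $X$ is tangent to the boundary. Each annulus $R$ has an embedded flow box in $\widehat M$, which contains the graph of $v$ for large $s$. Extend $a_0$ to the flow box so that it is constant along the flow. Let $\chi$ be a smooth cutoff on $\widehat M$, supported in the flow box and equal to $1$ near the circle $R(0,\cdot)$. Put
$$
\log\varrho=\log r+\chi\cdot(-\kappa\sigma a_0-\log r),
$$
with one such term for each $\gamma$. The bracket and its $X$-derivative are bounded. This gives (3), after enlarging $\Sigma_0$.

Finally, a diffeomorphism of the compact surface $S$ changes both $\rho$ and the metric $d\rho^2/(\kappa\rho)^2+dt^2$ by bounded factors. In the original coordinates $\Theta^n$ increases $\tau$ by at least $n\min\ell_0$, and our changes of $\tau$ are bounded and Lipschitz. This proves (4).
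\end{proof}

Deck transformations act on functions through their graphs. Thus
$$
(D\cdot h)(f(z))=h(z)+\ell(z).
$$
This action preserves order, and it preserves the set of instanton sections.

Interior H\"older and Schauder estimates \cite[Chapters 6 and 8]{GT}, together with Proposition \ref{prop:ref}(1), give the following.

\begin{lem}\label{lem:reg}
A weak solution of \eqref{eq:scalar} on an open set $U$ with $|h|\le K$ is smooth. At distance at least $1$ from $\dS\setminus U$, its derivatives of each order are bounded by constants depending only on $K$ and the order.
\end{lem}

\section{A priori $C^0$ estimates}

\subsection{The damped equation}

The full energy of $w_h$ is infinite. We make it finite by a weight which respects both the deck transformations and the solutions built on the ends. Put
$$
m_\e=\min(1,\varrho/\e),\qquad P_\e=m_\e P,\qquad m=m_\e(\cdot,0).
$$
For $|\tau|,|\tau'|\le K$, Proposition \ref{prop:ref} gives
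\begin{equation}\label{eq:coeff}
C_K^{-1}m\le P_\e(z,\tau)\le C_Km,\qquad
|P_\e(z,\tau)-P_\e(z,\tau')|\le C_Km\,|\tau-\tau'|,
\end{equation}
with $C_K$ independent of $\e$. For fixed $\e$, the function $m$ is comparable to $\rho$ and hence integrable. On any compact subset of $\dS\times\R$ we have $m_\e=1$ for small $\e$.

Let $H$ be the space of $h\in W^{1,2}_{\rm loc}(\dS)$ with $\int\rho|dh|^2<\infty$, and set
$$
B_\e(h,\psi)=\int_{\dS}\langle P_\e(z,h)(dh+\beta),d\psi\rangle .
$$

\begin{defn}
A function $h\in H$ is an \emph{$\e$-solution in the range $K$} if $B_\e(h,\psi)=0$ for every bounded $\psi\in H$ such that $d\psi=0$ almost everywhere on $\{|h|>K\}$.
\end{defn}

The space $H$ is preserved by $D$, and
\begin{equation}\label{eq:invariance}
B_\e(D\cdot h,\psi)=B_\e(h,\psi\circ f),
\end{equation}
because the integrand is defined in terms of objects on $M\setminus L$. So if $h$ is an $\e$-solution in the range $K$, then $D^k\cdot h$ is one in the range $K-|k|C_1$.

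\begin{lem}\label{lem:zero}
For all small $\e$ and all bounded $\psi\in H$ we have $|B_\e(0,\psi)|\le C\int_{\Sigma_0}|d\psi|$, with $C$ independent of $\e$.
\end{lem}

\begin{proof}
The form $m\,da_0$ is closed, since $m=1$ near $\Sigma_0$ and $m$ is a Lipschitz function of $a_0$ on each end outside $\Sigma_0$. Cutting $\psi$ off on $\{n\le s\le n+1\}$ produces an error $O(e^{-\kappa n})$, so $\int d\psi\wedge m\,da_0=0$. Hence
$$
B_\e(0,\psi)=-\int m\,d\psi\wedge\big(\beta\circ J(\cdot,0)-da_0\big),
$$
and the last factor is supported in $\Sigma_0$.
\end{proof}

\begin{lem}\label{lem:compare}
Let $h\in H$. Let $g$ be a bounded Lipschitz function on an open set $U\subset\dS$, and put $\psi_\delta=\min((h-g)_+/\delta,1)$. Suppose that $B_\e(h,\psi_\delta)\le B_\e(g,\psi_\delta)$ for all small $\delta>0$, the integrals being taken over $U$. Then $\int_U\rho|d\psi_\delta|^2\to0$ as $\delta\to0$.
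\end{lem}

\begin{proof}
The form $d\psi_\delta$ vanishes almost everywhere outside $E_\delta=\{0<h-g<\delta\}$. On this set
$$
P_\e(h)(dh+\beta)-P_\e(g)(dg+\beta)=\delta P_\e(h)d\psi_\delta+\big(P_\e(h)-P_\e(g)\big)(dg+\beta),
$$
and the last term is $O(\delta m)$ by \eqref{eq:coeff}. Pairing with $d\psi_\delta$ gives $\int m|d\psi_\delta|^2\le C\int_{E_\delta}m|d\psi_\delta|$. Hence $\int m|d\psi_\delta|^2\le C^2\int_{E_\delta}m$, which tends to zero.
\end{proof}

\subsection{Slabs with small area}

The next proposition is the main step of the paper. Put $K_1=C_1+1$.

\begin{prop}\label{prop:gap}
There are $\eta,\e_0>0$ with the following property. Let $\e<\e_0$, and let $h$ be an $\e$-solution in the range $K_1$ with
$$
|\{h\le0\}|\ge\mathcal A/3,\qquad |\{0<h<1\}|\le\eta .
$$
Then $h\le C_1$ almost everywhere. Likewise, if $|\{h\ge0\}|\ge\mathcal A/3$ and $|\{-1<h<0\}|\le\eta$, then $h\ge-C_1$ almost everywhere.
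\end{prop}

\begin{proof}
We prove the first assertion. The second follows by reversing the inequalities and replacing $D$ by $D^{-1}$.

Let $\Sigma_1=f(\Sigma_0)$. Choose a compact connected subsurface $\Omega\subset\dS$ which contains $\Sigma_0\cup\Sigma_1$ in its interior and satisfies $|\dS\setminus\Omega|\le\mathcal A/6$. Choose $\e_0$ so that $m_\e=1$ on $\Omega\times[-K_1,K_1]$ for $\e<\e_0$. The constants below are independent of $\e$ and $h$.

\smallskip
\emph{Step 1: the function $\Psi=\min(h_+,1)$ satisfies $\|\Psi\|^2_{W^{1,2}(\Omega)}\le C\eta$.}

We test the equation on a slab whose thickness decays like the area density. Choose $\Lambda$ so that $d_\infty:=\min(1,\Lambda\rho^2)$ equals $1$ on $\Omega$, and put
$$
d_n=\max(d_\infty,1/n),\qquad \psi=\min(h_+/d_n,1),\qquad E=\{0<h<d_n\}.
$$
Then $\psi$ is an admissible test function, and $|\nabla d_n|\le Cd_n$. On $E$ we have $h=d_n\psi$. By \eqref{eq:coeff}, on this set
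$$
P_\e(h)(dh+\beta)-P_\e(0)\beta=d_nP_\e(h)\,d\psi+O(m\,d_n).
$$
Pair this with $d\psi$ and integrate. We have $B_\e(h,\psi)=0$, and $m\,d_n=1$ on $\Sigma_0$. So Lemma \ref{lem:zero} yields
$$
\int m\,d_n|d\psi|^2\le C\int_Em\,d_n|d\psi| .
$$
On $\Omega$ we have $\psi=\Psi$ and $m\,d_n=1$. The Cauchy--Schwarz inequality therefore gives
$$
\int_\Omega|d\Psi|^2\le C\int_Em\,d_n\le C\int_{\{0<h<1\}}\rho^2+\frac Cn\int_{\dS}m .
$$
Let $n\to\infty$. Since $\rho^2d\mathrm{vol}$ is comparable to $d\beta$, we get $\int_\Omega|d\Psi|^2\le C\eta$. The function $\Psi$ vanishes on a subset of $\Omega$ of area at least $\mathcal A/6$, so the Poincar\'e inequality completes this step.

\smallskip
\emph{Step 2: if $\eta$ is small, then $h\le1/2$ near $\Sigma_1$.}

Consider coordinate discs $\{|x|\le r_0\}\subset\Omega$ centered at points of $\Sigma_1$, obtained by translation from finitely many charts. On such a disc put
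$$
g=\tfrac12-|x|^2/r_0 .
$$
For $r_0\le1/4$ we have $1/4\le g\le1/2$. The gradient of $g$ is bounded independently of $r_0$, and its coordinate Hessian is $-2/r_0$ times the identity. We can thus fix $r_0$ so small that $\Div(P(z,g)(dg+\beta))\le0$ on all these discs. Cover $\Sigma_1$ by finitely many of the discs $\{|x|<r_0/2\}$.

By Step 1 and Fubini's theorem, each has a concentric circle of radius $r\in(r_0/2,r_0)$ on which the $W^{1,2}$-norm of $\Psi$ is at most $C\sqrt\eta$. Fix $\eta$ so small that this forces $\Psi\le1/4$ on the circle. Then the trace of $h$ on it is at most $g$.

On $U=\{|x|<r\}$, the functions $\psi_\delta$ of Lemma \ref{lem:compare} therefore lie in $W^{1,2}_0(U)$. Extended by zero, they are admissible test functions, and
$$
B_\e(h,\psi_\delta)=0\le B_\e(g,\psi_\delta).
$$
By Lemma \ref{lem:compare} and the Poincar\'e inequality, $\psi_\delta\to0$ in $L^2(U)$. But $\psi_\delta$ converges pointwise to the indicator function of $\{h>g\}$. Hence $h\le g\le1/2$ on $U$.

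\smallskip
\emph{Step 3: the global bound.}

Now take $g=D\cdot0$ and $U=\dS$, so that $2\le g\le C_1$. By Step 2 the functions $\psi_\delta$ vanish on a fixed neighborhood of $\Sigma_1$. For $\delta<1$ they are admissible, so $B_\e(h,\psi_\delta)=0$. By \eqref{eq:invariance} and Lemma \ref{lem:zero},
$$
B_\e(g,\psi_\delta)=B_\e(0,\psi_\delta\circ f)=0 .
$$
Lemma \ref{lem:compare} and the Poincar\'e inequality give $\psi_\delta\to0$ in $L^2_{\rm loc}$. Thus $h\le g\le C_1$.
\end{proof}

\subsection{The uniform bound}

For a measurable function $h:\dS\to\R$, define its \emph{level} $c(h)$ to be the unique number $c$ with
$$
\int_{\dS}\arctan(h-c)\,d\beta=0 .
$$
The level is continuous under almost everywhere convergence, and $h<h'$ implies $c(h)<c(h')$. From $\frac\pi4|\{h>c+1\}|\le\frac\pi2|\{h<c\}|$ and the symmetric inequality we obtain
\begin{equation}\label{eq:level}
|\{h\le c(h)+1\}|\ge\mathcal A/3,\qquad|\{h\ge c(h)-1\}|\ge\mathcal A/3 .
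\end{equation}

\begin{thm}\label{thm:C0}
For every $c_0>0$ there are constants $C<K$ with the following property. If $\e<\e_0$ and $h$ is an $\e$-solution in the range $K$ with $|c(h)|\le c_0$, then $|h|\le C$.
\end{thm}

\begin{proof}
Put $k_0=\lceil(c_0+1)/2\rceil$ and $k_1=k_0+\lceil\mathcal A/\eta\rceil$. Let $C=(k_1+1)C_1$ and $K=C+1$. For $k_0\le k\le k_1$, the function $h_k=D^{-k}\cdot h$ is an $\e$-solution in the range $K_1$.

For each $z$, the numbers $h_k(f^{-k}(z))$ decrease by at least $2$ when $k$ increases by $1$. Since $f$ preserves area, \eqref{eq:level} gives $|\{h_k\le0\}|\ge\mathcal A/3$ for $k\ge k_0$. It also follows that the sets $f^k(\{0<h_k<1\})$ are pairwise disjoint. So $|\{0<h_k<1\}|\le\eta$ for some $k\in[k_0,k_1]$.

Proposition \ref{prop:gap} gives $h_k\le C_1$, and hence $h\le(k+1)C_1\le C$. The lower bound is proved in the same way.
\end{proof}

\section{Existence and ordering of instanton sections}

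\begin{prop}\label{prop:exist}
For every $c\in\R$ there is an instanton section of level $c$. If $|c|\le c_0$, it can be chosen with $|h|\le C$, where $C$ is the constant of Theorem \ref{thm:C0}.
\end{prop}

\begin{proof}
Take $K$ from Theorem \ref{thm:C0} and fix $\e<\e_0$. The set $\mathcal C=\{v:|v|\le K\}$ is closed and convex in $L^2(d\beta)$. For $v\in\mathcal C$, apply the Lax--Milgram theorem in the Hilbert space $H/\R$. It gives a unique $h_v\in H$ of level $c$ with
\begin{equation}\label{eq:linear}
\int\langle P_\e(z,v)(dh_v+\beta),d\psi\rangle=0\qquad\text{for all }\psi\in H.
\end{equation}
The integrals $\int\rho|dh_v|^2$ are bounded independently of $v$. By \eqref{eq:level} and the Poincar\'e inequality, the functions $h_v$ are bounded in $W^{1,2}_{\rm loc}$. By Rellich's theorem, the map
$$
\mathcal C\to\mathcal C,\qquad v\mapsto\max(-K,\min(h_v,K))
$$
has precompact image.

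This map is continuous. Indeed, if $v_n\to v$, then along a subsequence $v_n$ and $h_{v_n}$ converge almost everywhere and $dh_{v_n}$ converges weakly. The limit of $h_{v_n}$ has level $c$ and satisfies \eqref{eq:linear}, so it is $h_v$.

Schauder's theorem gives a fixed point $v$. Then $h^\e=h_v$ is an $\e$-solution in the range $K$. By Theorem \ref{thm:C0}, $|h^\e|\le C<K$. Consequently $B_\e(h^\e,\psi)=0$ for every bounded $\psi\in H$.

On a given compact set, $h^\e$ solves \eqref{eq:scalar} once $\e$ is small. By Lemma \ref{lem:reg}, a sequence of these functions with $\e\to0$ converges in $C^\infty_{\rm loc}$ to a solution $h$ of level $c$ with $|h|\le C$. Finally, take $\psi$ equal to $1$ far out on one end and to $0$ outside that end. Since $d\psi$ has compact support, the identity $B_\e(h^\e,\psi)=0$ passes to the limit. It says that the charge at this end is zero.
\end{proof}

\begin{prop}\label{prop:order}
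Any two instanton sections $h,h'$ satisfy $h<h'$, $h=h'$ or $h>h'$ on all of $\dS$.
\end{prop}

\begin{proof}
Put $u=h-h'$. The difference of the two fields in \eqref{eq:scalar} is
$$
V(u)=P(z,h)\,du+u\,Z,\qquad Z=\int_0^1\del_\tau P(z,h'+xu)\,dx\;(dh'+\beta).
$$
It has zero divergence and zero flux through each end. By Lemma \ref{lem:reg}, $u$ and the coefficients of $V$ are bounded with all derivatives. By Lemma \ref{lem:sign} it suffices to prove that the nonnegative measure $\mu=\Div V(u_+)$ vanishes.

By \eqref{eq:mass}, the total mass of $\mu$ is the limit of the sum over the ends of the averaged fluxes $\Phi(n)$ of $V(u_+)$. These are bounded, so $\mu$ is finite.

Translate an end by $n$. Along a subsequence, $u$ and the coefficients converge in $C^\infty_{\rm loc}(\R\times\R/T\Z)$ to a solution $u_\infty$ of an equation $\Div V_\infty(u_\infty)=0$ of the same kind. The translates of $V(u_+)$ converge weakly to $V_\infty((u_\infty)_+)$. This limit has zero divergence because $\mu$ is finite.

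By Lemma \ref{lem:sign}, $(u_\infty)_+$ is either $0$ or $u_\infty$. In both cases the flux of $V_\infty((u_\infty)_+)$ is zero. Thus $\Phi(n)\to0$ on every end along a subsequence, and $\mu=0$.
\end{proof}

\begin{cor}\label{cor:family}
Each point of $\dS\times\R$ lies on the graph of exactly one instanton section. The section $h_y$ through $(z_0,y)$ depends continuously on $y$ in $C^\infty_{\rm loc}$, and $\sup|h_y|$ is locally bounded in $y$. Moreover $\Theta\cdot h_y>h_y$.
\end{cor}

\begin{proof}
By Propositions \ref{prop:exist} and \ref{prop:order}, there is exactly one instanton section of each level $c$. It is strictly increasing in $c$, and its supremum norm is locally bounded in $c$. Lemma \ref{lem:reg} and uniqueness show that it is continuous in $c$ in $C^\infty_{\rm loc}$.

The family contains $D^k\cdot h$ for every member $h$ and every $k\in\Z$. So its value at any point is a continuous increasing bijection $\R\to\R$, as a function of $c$. This proves the first two assertions.

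If $\Theta\cdot h\le h$, then $D\cdot h\le h$. This is impossible because $\sup(D\cdot h)\ge\sup h+2$. The last assertion now follows from Proposition \ref{prop:order}.
\end{proof}

\section{Asymptotic behavior of instanton sections}

Fix an end of $\dS$. Near the cylinder over $\gamma_b$ we use the local diffeomorphism
$$
\R\times\gamma_b^*\xi\ni(s',t',\zeta)\mapsto\big(\sigma s',\exp_{\gamma_b(t')}\zeta\big)\in\R\times M .
$$
For an instanton section $h$, the form $w_h^*\lambda\circ j_h$ has a primitive $a$ on this end. The map $(a,w_h)$ is holomorphic for the usual cylindrical almost complex structure, and for large $s$ it lifts to the coordinates $(s',t',\zeta)$. As in \cite[\S6]{OW}, we study it by passing to limits of translates.

\begin{prop}\label{prop:asym}
The lifted end of $(a,w_h)$ is, outside a compact set, the graph of a nowhere zero section $\zeta_h(s',t')$ over a half-cylinder $\{s'\ge s'_0\}$. This section has winding number $0$. For every $\delta<\kappa$ it is $O(e^{-\delta s'})$ with all derivatives. The number $s_0'$ and the constants are uniform when $\sup|h|$ and the value of $a$ at a fixed point stay bounded.
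\end{prop}

\begin{proof}
Write $\alpha=w_h^*\lambda$. By Lemma \ref{lem:reg}, $\alpha$, $da$ and $j_h$ are bounded with all derivatives in the coordinates $(s,t)$. Since the flow is smooth and preserves $\gamma$, the component $\zeta$ is $O(e^{-\kappa s})$ with all derivatives.

We have $da\wedge\alpha=\langle P\alpha,\alpha\rangle\,d\mathrm{vol}$ and $\oint\alpha=\sigma T+O(e^{-\kappa s})$. For large $s_1<s_2$ it follows that
$$
C^{-1}(s_2-s_1)\le\int_{\{s_1\le s\le s_2\}}da\wedge\alpha
=\sigma T\big(a(s_2,0)-a(s_1,0)\big)+O(1).
$$
The equality is Stokes' theorem for $(a-a(s_1,0))\alpha$, using $|da|\le C$ and $d\alpha=O(e^{-2\kappa s})$. Thus $s'=\sigma a$ satisfies
\begin{equation}\label{eq:proper}
C^{-1}(s_2-s_1)-C\le s'(s_2,t_2)-s'(s_1,t_1)\le C(s_2-s_1)+C .
\end{equation}

Consider the map $F(s,t)=(s',t')$. It satisfies $dt'\circ j_h=ds'+O(e^{-\kappa s})$ and has degree one on circles. Take any sequence of sections obeying the given bounds, translate by $s_n\to\infty$, and subtract $s'(s_n,0)$ from $s'$. A subsequence converges in $C^\infty_{\rm loc}$ to a map of full cylinders which is holomorphic for the limiting complex structure. By \eqref{eq:proper} the limit is proper and of degree one, so it is biholomorphic.

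It follows that the Jacobian of $F$ has a uniform positive lower bound for large $s$. Over a half-cylinder $\{s'\geq s_0'\}$, the map $F$ is therefore a covering of degree one, and its inverse has bounded derivatives. This gives the graph $\zeta_h$, with decay $O(e^{-cs'})$ for some uniform $c>0$. The flow deforms the end to the annulus $R$ in the complement of $\gamma$. So $\zeta_h$ has no zeros and has winding number $0$.

It remains to improve the rate if $c<\kappa$. The equation for a holomorphic graph reads
$$
\del_{s'}\zeta_h-A\zeta_h=O\big(|\zeta_h|(|\zeta_h|+|\nabla\zeta_h|)\big)=O(e^{-2cs'}),
$$
with the corresponding bounds on derivatives. Choose $c'$ with $c<c'<\min(2c,\kappa)$ such that $-c'$ is not an eigenvalue. Expansion in eigenfunctions and variation of constants give
$$
\zeta_h=\sum_{-c'<\nu\le-c}e^{\nu s'}e_\nu(t')+O(e^{-c's'}),\qquad Ae_\nu=\nu e_\nu,
$$
with a uniform bound for the remainder and its derivatives. If the sum were nonzero, its leading term would determine the winding number of $\zeta_h$. By (A1) and the choice of $\kappa$, that number would be positive. So the sum vanishes. Finitely many repetitions reach any rate $\delta<\kappa$.
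\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
On each end, $j_h$ is uniformly quasiconformal to the standard structure of a half-cylinder. Hence the ends are punctures. The charges vanish, so Hodge theory on the closed surface gives \eqref{eq:hofer}.

Near a puncture, the function $a$ in \eqref{eq:hofer} differs from the primitive used above by a local primitive of $\theta$, which is bounded. Properness, the signs and the asymptotic orbits thus follow from Proposition \ref{prop:asym}. By Stokes' theorem, $\int d(\varphi(a)w_h^*\lambda)$ is the sum over the ends of $\sigma T\varphi(\sigma\infty)$. The Hofer energy is therefore finite.
\end{proof}

\section{Smoothness of the fibration}\label{sec:smooth}

Fix $y_0$ and put $h=h_{y_0}$. Let $W$ be a finite dimensional space of compactly supported closed one-forms on $\dS$ which maps isomorphically onto the classes in $H^1(\dS;\R)$ that vanish on the ends. There are unique $\omega_y\in W$ and $a_y$ with $a_y(z_0)=0$ such that
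\begin{equation}\label{eq:first}
(dh_y+\beta)\circ J(z,h_y)=da_y+\omega_y .
\end{equation}
By Corollary \ref{cor:family} they depend continuously on $y$ in $C^\infty_{\rm loc}$.

For $\omega\in W$, define an almost complex structure $J_\omega$ on $\R\times\dS\times\R$, with coordinates $(a,z,\tau)$, as follows. We require that the form $da+\omega+i\lambda$ and the projection to $(T_z\dS,J(z,\tau))$ be complex linear. Then \eqref{eq:first} says that the graph $C_y$ of $(a_y,h_y)$ is $J_{\omega_y}$-holomorphic. Where $\omega$ vanishes, $J_\omega$ is the pull-back of the cylindrical structure on $\R\times M$.

Let $\Omega\subset\dS$ be any compact subsurface whose interior contains $z_0$ and the supports of the forms in $W$. Let $\mathsf N$ be the normal bundle of $C_{y_0}$. Extend the map $C_{y_0}\to\R\times M$ to a local diffeomorphism from a disc bundle in $\mathsf N$, chosen as follows. Over $\Omega$ its fibers are given by translation in $(a,\tau)$. Far out on the ends they are given by translation in $\zeta$. The structures $J_\omega$ induce almost complex structures on this disc bundle.

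On each end choose $\delta\in(0,\kappa)$ such that $A$ has no eigenvalue in $(-\kappa,-\delta]$. The condition that the graph of a small section $\mathsf n$ be $J_{\omega_{y_0}+\omega}$-holomorphic is a nonlinear Cauchy--Riemann equation $\mathcal N(\mathsf n,\omega)=0$. For any $k\ge2$,
$$
\mathcal N:e^{-\delta s'}W^{k+1,2}(\mathsf N)\times W\to e^{-\delta s'}W^{k,2}(\Lambda^{0,1}\otimes\mathsf N)
$$
is smooth near the origin. Its derivative in $\mathsf n$ at the origin is a real linear Cauchy--Riemann operator. By Proposition \ref{prop:asym}, this operator converges exponentially to $\del_{s'}-A$ on each end. Hence $d\mathcal N(0)$ is Fredholm \cite{LM}.

The fields $\del_a$ and $\del_\tau$ form an oriented frame of $\mathsf N$ everywhere. We write sections as $\mathsf n=\dot a\,\del_a+u\,\del_\tau$.

\begin{lem}\label{lem:kernel}
Let $(\mathsf n,\dot\omega)\in\ker d\mathcal N(0)$. Then either $u$ has no zeros, or $u=0$, $\dot\omega=0$ and $\dot a$ is constant.
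\end{lem}

\begin{proof}
The linearized equation does not depend on the choice of tubular neighborhood, so we may compute it from \eqref{eq:first}. It is
\begin{equation}\label{eq:lin}
du\circ j_h+u\,(dh+\beta)\circ\del_\tau J=d\dot a+\dot\omega .
\end{equation}
In particular $V(u)=P\,du+u\,\del_\tau P\,(dh+\beta)$ has zero divergence. We claim that on each end, outside $\Omega$, the outward flux of $V(u_+)$ through almost every circle $\{s\}\times\R/T\Z$ is nonpositive. We may assume that $u$ does not vanish identically on this end.

The normal part of $\del_a$ is $-\sigma\del_{s'}\zeta_h$. It solves the linearized equation, so by (A2) it has the form $e^{\nu s'}(e_\nu+o(1))$. Integrating in $s'$ shows that $e_\nu$ has the same winding number as $\zeta_h$, namely $0$.

For each $x\in\R$, the section $\mathsf n-x\del_a$ is a nonzero solution which is $O(e^{-\delta s'})$. By (A2) and the choice of $\delta$, its leading eigenvalue is at most $-\kappa$. By (A1), its winding number on distant circles is at most $0$. Hence, with $G=\dot a+iu$, the function $G-x$ has nonpositive winding number on distant circles.

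By \eqref{eq:lin}, $|\overline\del(G-x)|\le C|G-x|$ outside $\Omega$. The zeros of $G-x$ thus have positive index, by the similarity principle. Therefore $\wind(G(s,\cdot)-x)\le0$ on \emph{every} circle outside $\Omega$ on which $G\ne x$.

The points where $u=0$ and $du=0$ are isolated \cite{HW}. By Sard's theorem, $0$ is a regular value of $u(s,\cdot)$ for almost every $s$. For such $s$, \eqref{eq:lin} shows that the flux of $V(u_+)$ is
$$
-\int_{\{t\,:\,u(s,t)>0\}}d\dot a=\int_\R\wind(G(s,\cdot)-x)\,dx\le0 .
$$
The equality holds because both sides are the sum of the values of $\dot a$ at the upward zero crossings of $u(s,\cdot)$, minus the sum at the downward ones. This proves the claim.

By \eqref{eq:mass} and Lemma \ref{lem:sign}, either $u$ has no zeros or $u=0$. In the second case $d\dot a+\dot\omega=0$. By the choice of $W$, this gives $\dot\omega=0$, and $\dot a$ is constant.
\end{proof}

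\begin{proof}[Proof of Theorem \ref{thm:main}(1) and (2)]
Existence and uniqueness of $h_y$ are contained in Corollary \ref{cor:family}. For $y$ near $y_0$, the curve $C_y$ is the graph of a section $\mathsf n_y$ of $\mathsf N$. As $y\to y_0$, we have $\mathsf n_y\to0$ in $C^\infty_{\rm loc}$. Proposition \ref{prop:asym}, applied with a rate between $\delta$ and $\kappa$, shows that the convergence also holds in the weighted norm.

By Lemma \ref{lem:kernel}, the map
$$
\mathcal G(\mathsf n,\omega)=\big(\mathcal N(\mathsf n,\omega),\ \mathsf n(z_0)\big)
$$
has an injective Fredholm derivative at the origin. By the inverse function theorem it has a smooth local left inverse. Since
$$
\mathcal G(\mathsf n_y,\omega_y-\omega_{y_0})=\big(0,\ (y-y_0)\del_\tau\big),
$$
the pair $(\mathsf n_y,\omega_y)$ is smooth in $y$. Its derivative at $y_0$ lies in $\ker d\mathcal N(0)$ and has $u(z_0)=1$. By Lemma \ref{lem:kernel}, $u>0$ everywhere.

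Over $\Omega$, the $\tau$-component of $\mathsf n_y$ is $h_y-h$. Since $\Omega$, $k$ and $y_0$ were arbitrary, $h_y(z)$ is smooth in $(z,y)$ and $\del_yh_y>0$. Together with Corollary \ref{cor:family}, this proves (1).

In the coordinates $(z,y)$, the deck transformation has the form $\Theta(z,y)=(f_0(z),\vartheta(y))$. Here $\vartheta$ is a diffeomorphism of $\R$, and $\vartheta(y)>y$ by Corollary \ref{cor:family}. The coordinate $y$ therefore descends to a smooth fibration
$$
M\setminus L=(\dS\times\R)/\Theta\longrightarrow\R/\vartheta\cong S^1 ,
$$
and each $w_{h_y}$ maps $\dS$ diffeomorphically onto a fiber. This proves (2).
\end{proof}

\appendix

\section{The positive part of a solution}

This appendix records the form of Kato's inequality used above. On a connected Riemannian surface let $V(u)=P\,du+uZ$, where $P$ is a smooth positive symmetric endomorphism and $Z$ is a smooth one-form. Note that $V(u_+)=1_{\{u>0\}}V(u)$ almost everywhere.

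\begin{lem}\label{lem:sign}
Let $u$ be a smooth solution of $\Div V(u)=0$. Then $\mu=\Div V(u_+)$ is a nonnegative measure. If $\mu=0$, then $u>0$, $u<0$ or $u=0$ everywhere.
\end{lem}

\begin{proof}
Let $\chi\ge0$ be smooth with compact support, and put $\psi_\delta=\min(u_+/\delta,1)$. Testing the equation with $\chi\psi_\delta$ gives
$$
-\int\psi_\delta\langle V(u),d\chi\rangle
=\frac1\delta\int_{\{0<u<\delta\}}\chi\,\big(\langle P\,du,du\rangle+u\langle Z,du\rangle\big)
\ge-\int_{\{0<u<\delta\}}\chi|Z||du| .
$$
The right side tends to zero with $\delta$, so $\mu\ge0$.

If $\mu=0$, then $u_+$ is a nonnegative weak solution. By Harnack's inequality \cite[Theorem 8.20]{GT}, it is positive everywhere or zero everywhere. In the second case apply the same inequality to $-u$.
\end{proof}

On an end of $\dS$, let $\Phi(n)=\int_{\{n\le s\le n+1\}}\langle V(u_+),ds\rangle$ be the averaged outward flux. Test $\mu$ with the function which equals $1$ up to $s=n$ and decreases linearly to $0$ at $s=n+1$ on every end. Monotone convergence gives
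\begin{equation}\label{eq:mass}
\mu(\dS)=\lim_{n\to\infty}\sum_{\rm ends}\Phi(n).
\end{equation}

\begin{thebibliography}{CDHR}

\bibitem[Ab]{Ab} C. Abbas, \emph{Holomorphic open book decompositions}, Duke Math. J. 158 (2011); arXiv:0907.3512.

\bibitem[ACH]{ACH} C. Abbas, K. Cieliebak, H. Hofer, \emph{The Weinstein conjecture for planar contact structures in dimension three}, Comment. Math. Helv. 80 (2005).

\bibitem[Ar]{Ar} M. Artola, \emph{Sur une classe de probl\`emes paraboliques quasi-lin\'eaires}, Boll. Un. Mat. Ital. B (6) 5 (1986).

\bibitem[vB]{vB} J. von Bergmann, \emph{Embedded $\mathcal H$-holomorphic maps and open book decompositions}, arXiv:0907.3939.

\bibitem[CDHR]{CDHR} V. Colin, P. Dehornoy, U. Hryniewicz, A. Rechtman, \emph{Generic properties of $3$-dimensional Reeb flows: Birkhoff sections and entropy}, Comment. Math. Helv. 99 (2024); arXiv:2202.01506.

\bibitem[CDR]{CDR} V. Colin, P. Dehornoy, A. Rechtman, \emph{On the existence of supporting broken book decompositions for contact forms in dimension 3}, Invent. Math. 231 (2023).

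\bibitem[CM]{CM} G. Contreras, M. Mazzucchelli, \emph{Existence of Birkhoff sections for Kupka--Smale Reeb flows of closed contact 3-manifolds}, Geom. Funct. Anal. 32 (2022).

\bibitem[DF]{DF} A. Doicu, U. Fuchs, \emph{A compactness result for $\mathcal H$-holomorphic curves in symplectizations}, J. Symplectic Geom. 19 (2021).

\bibitem[GT]{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[HW]{HW} P. Hartman, A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953).

\bibitem[Ho]{Ho} H. Hofer, \emph{Holomorphic curves and real three-dimensional dynamics}, Geom. Funct. Anal. (2000), Special Volume, Part II.

\bibitem[HWZ1]{HWZ1} H. Hofer, K. Wysocki, E. Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II: embedding controls and algebraic invariants}, Geom. Funct. Anal. 5 (1995).

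\bibitem[HWZ2]{HWZ2} H. Hofer, K. Wysocki, E. Zehnder, \emph{Finite energy foliations of tight three-spheres and Hamiltonian dynamics}, Ann. of Math. 157 (2003).

\bibitem[HSW]{HSW} U. Hryniewicz, P. Salom\~ao, K. Wysocki, \emph{Genus zero global surfaces of section for Reeb flows and a result of Birkhoff}, arXiv:1912.01078.

\bibitem[LM]{LM} R. Lockhart, R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 12 (1985).

\bibitem[Mo]{Mo} J. Moser, \emph{Minimal solutions of variational problems on a torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986).

\bibitem[OW]{OW} Y.-G. Oh, R. Wang, \emph{Analysis of contact Cauchy--Riemann maps I: a priori $C^k$ estimates and asymptotic convergence}, Osaka J. Math. 55 (2018).

\bibitem[Si]{Si} R. Siefring, \emph{Relative asymptotic behavior of pseudoholomorphic half-cylinders}, Comm. Pure Appl. Math. 61 (2008).

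\bibitem[We1]{We1} C. Wendl, \emph{Finite energy foliations on overtwisted contact manifolds}, Geom. Topol. 12 (2008).

\bibitem[We2]{We2} C. Wendl, \emph{Open book decompositions and stable Hamiltonian structures}, Expo. Math. 28 (2010).

\end{thebibliography}

\end{document}
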